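\documentclass[reqno]{amsart}
\usepackage[a4paper,hmarginratio=1:1]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{warning}[theorem]{Warning}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\mfrak}{\mathfrak{m}}
\newcommand{\rmH}{\mathrm{H}}
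\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\title{Periodic families of every height in the stable stems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every height $n$ and every prime $p>n+1$, the stable homotopy groups of spheres contain infinite $v_n$-periodic families, detected by the $K(n)$-local sphere. For $n\geq 2$, the $n$-th layer of the chromatic filtration has unbounded rank and exponent. The proof combines the recent filtered form of chromatic splitting with a weight argument in the uncompleted homology of the $K(n)$-local sphere. At large primes, we also prove a vanishing theorem for the cohomology of the Morava stabilizer group, and deduce that Greek letter elements of all heights are non-zero for generic exponents.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

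The periodicity theorem produces candidates for $v_n$-periodic families in the stable stems at every height. This paper, which has two parts, is about showing that these candidates are non-zero.

In the first part we do so for all $p>n+1$. Our tool is the uncompleted homology of the $K(n)$-local sphere, the invariant studied by Barthel and Pstr\k{a}gowski in \cite{BP}. In the second part we turn to the cohomology of the Morava stabilizer group and treat the corresponding question on the Adams--Novikov $E_2$-page.

\subsection*{Main results}
Chromatic homotopy theory began with three infinite families in $\pi_*S$: the $\alpha$-family of Adams \cite{Adams}, the $\beta$-family of Smith for $p\geq 5$ \cite{Smith}, and the $\gamma$-family of Toda for $p\geq 7$ \cite{Toda}. The last of these was shown to be non-zero by Miller, Ravenel and Wilson \cite{MRW}. Each comes from a self-map of a Smith--Toda complex. At a fixed prime this construction cannot go on indefinitely, as Nave proved that $V(\frac{p+1}{2})$ does not exist for $p\geq 7$ \cite{Nave}.

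Hopkins and Smith \cite{HS} provide a substitute at all heights. There are generalized Moore spectra $V$ with
\[
BP_*V\cong BP_*/(p^{a},v_1^{a_1},\ldots,v_{n-1}^{a_{n-1}}),
\]
and each admits a self-map $v\colon\Sigma^dV\to V$ inducing a power of $v_n$. Composing with the inclusion of the bottom cell and the projection to the top cell gives
\[
\alpha_m\colon S^{md}\xrightarrow{\ i\ }\Sigma^{md}V\xrightarrow{\ v^m\ }V\xrightarrow{\ j\ }S^{D}.
\]
The periodicity theorem guarantees that $v^m$ is essential, but it says nothing about $\alpha_m$. In the chromatic spectral sequence, $\alpha_m$ could be cancelled by a class of lower height. For $n\leq 3$ this can be examined using explicit computations at heights one and two. At a general height there are no such computations, and to our knowledge it has been open whether any of these elements survive.

\begin{thma}[\ref{thm:families}]
Let $p>n+1$. There is an explicit integer $c=c(p,n)\geq 0$, equal to zero if $2p-2>(n-1)(n-2)$, with the following property. For any $V$ and $v$ as above, every arithmetic progression of positive integers contains an arithmetic progression of $m$ for which the image of $\alpha_m$ in $\pi_*L_{K(n)}S$ has order at least $p^{a-c}$.
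\end{thma}

As $a$ can be chosen freely, the stable stems contain infinite $v_n$-periodic families whenever $p>n+1$. For instance, there are $v_4$- and $v_5$-periodic families at $p=7$, although $V(4)$ does not exist at this prime.

Recall that the chromatic filtration of the stable stems is given by
\[
F^n\pi_tS=\ker(\pi_tS\to\pi_tL_{n-1}S).
\]
The elements $\alpha_m$ lie in $F^n$, and those of Theorem A with $a>c$ do not lie in $F^{n+1}$. Using several Moore spectra at once, we find that the layers are large.

\begin{thmb}[\ref{thm:layers}]
Let $n\geq 2$ and $p>n+1$. For every $r\geq 1$ there is an arithmetic progression of stems $t>0$ in which $F^n\pi_tS/F^{n+1}\pi_tS$, and even its image in $\pi_tL_{K(n)}S$, contains a subgroup isomorphic to $(\Z/p^r)^r$.
\end{thmb}

The idea is to run the families backwards. After $E(n)$-localization $v$ is invertible, so $\alpha_m$ makes sense for $m<0$. These negative elements are easy to detect, since they have non-zero Hurewicz image in $BP_*L_nS$. This says nothing yet about $m>0$, because the $E(n)$-local sphere has no periodicity relating the two ranges. The $K(n)$-local sphere does: if $\alpha_m$ is non-zero there for one $m$, it is non-zero along a whole arithmetic progression. Everything therefore depends on the following statement, where $\Sph$ denotes the $p$-complete sphere.

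\begin{thmc}[\ref{thm:kernel}]
Let $p>n+1$ and $t<-n^2-1$. The kernel of
\[
BP_t(L_n\Sph)\longrightarrow BP_t(L_{K(n)}S)
\]
is killed by $p^{c}$.
\end{thmc}

This complements \cite[Theorem E]{BP}, which identifies the zeroth derived limit contributing to the homology of $L_{K(n)}S$ with the homology of $\Sph$. Theorem C concerns the other part of $BP_*L_n\Sph$, its top local cohomology.

Theorem C would be immediate from Hopkins' chromatic splitting conjecture \cite{Hovey}, but the strong form of that conjecture is false already at height three \cite{OAI3}. What we use instead is the theorem of \cite{OAI1} that for $p>n+1$ the predicted summands do occur as the layers of a filtration. We need to know nothing about how these layers are attached. An Adams operation acts on each of them with a weight different from its weight on the target, and this bounds the kernel.

In the second part we give a different argument, which takes place on the $E_2$-page. Write $E$ for Morava $E$-theory of height $n$ and $\G_n$ for the extended Morava stabilizer group.

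\begin{thmd}[\ref{prop:finite}, \ref{thm:vanishing}, \ref{thm:greek}, \ref{thm:allprimes}]
Suppose that each $\rmH^s_{\mathrm{cts}}(\G_n,E_t)$ is a finitely generated $\Z_p$-module. This is the case if $p>n+1$ and $2p-1>n^2$. Then:
\begin{enumerate}
\item $\rmH^s_{\mathrm{cts}}(\G_n,E_t)=0$ for $s<n$ and $t\ll0$;
\item every arithmetic progression of positive integers contains an arithmetic progression of $m$ for which the Greek letter element $\alpha^{(n)}_m\in\Ext^n_{BP_*BP}(BP_*,BP_*)$ is non-zero;
\item the conclusions of Theorems A and B hold, with $c=0$.
\end{enumerate}
\end{thmd}

Part (2) is known for $n\leq 3$ by \cite{MRW}. For $n<p$, Wang and Zheng \cite{WZ} showed that $\alpha^{(n)}_m\neq0$ when $m\not\equiv0,\ldots,n-1$ modulo $p$. This excludes the multiples of $p$, which are the exponents that the periodicity theorem provides.

We rely on two recent preprints, whose main statements we quote as Theorems \ref{thm:splitting} and \ref{thm:fg} and do not reprove. The first part uses only \cite{OAI1}. The second uses only the finite generation theorem of \cite{OAI2}. When $p>n+1$ and $2p-1>n^2$, Theorems A and B thus have two independent proofs.

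Several of the other ingredients are classical. The negative families are implicit in Ravenel's computation of $\pi_*L_nBP$ \cite{Rav84}. The $p$-adic interpolation of $K(n)$-local homotopy groups goes back to Hopkins, Mahowald and Sadofsky \cite{HMS}. Devinatz's approach to the generating hypothesis \cite{Dev} is an earlier use of periodicity, together with splitting and finiteness properties of local spheres, to reach the stable stems.

Our results have two limitations. We do not settle the primes $p\leq n+1$, where Theorem D only reduces the problem to a finiteness statement about the $E_2$-page. We also give no bound on the moduli of the progressions.

\subsection*{Outline of document}
Part 1 consists of Sections \ref{sec:families} through \ref{sec:stems}. We define the families and prove the interpolation statement in Section \ref{sec:families}, and compute their Hurewicz images in Section \ref{sec:negative}. Theorem C is proved in Section \ref{sec:homology}, and Theorems A and B in Section \ref{sec:stems}. Part 2 contains the vanishing theorem, in Section \ref{sec:vanishing}, and its applications, in Section \ref{sec:greek}.

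\part{Periodic families and the homology of the $K(n)$-local sphere}

In this part we detect periodic families in negative degrees, and then move them into the stable stems.

\section{Periodic families}\label{sec:families}

\begin{notation}
We fix a prime $p$ and a height $n\geq1$, and work with $p$-local spectra. We write $S$ for the sphere, $\Sph$ for its $p$-completion, $K=K(n)$, and $S_K=L_KS$. Localization at $E(j)$ is denoted by $L_j$, and $v_0=p$. Arithmetic progressions are always infinite.
\end{notation}

\begin{definition}
A \emph{generalized Moore spectrum} of type $n$ is the last term $V=V_n$ of a sequence in which $V_0=S$ and $V_{h+1}$ is the cofibre of a map
\[
w_h\colon\Sigma^{a_h|v_h|}V_h\to V_h
\]
inducing multiplication by $v_h^{a_h}$ on $BP$-homology. Thus
\[
BP_*V_h\cong BP_*/J_h,\qquad J_h=(v_0^{a_0},\ldots,v_{h-1}^{a_{h-1}}).
\]
We write $J=J_n$ and $a=a_0$. A \emph{periodic Moore spectrum} is such a $V$ together with a $v_n$-self-map $v\colon\Sigma^dV\to V$ inducing multiplication by $v_n^N$ on $BP_*V$, for some $N\geq 1$.
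\end{definition}

Every generalized Moore spectrum admits such a self-map, by the periodicity theorem \cite{HS}; see also \cite[\S4]{HSt}. By induction, there are periodic Moore spectra of every type with any prescribed $a\geq1$.

Let $i\colon S\to V$ be the inclusion of the bottom cell. Let $j\colon V\to S^D$ be the projection to the top cell, which is the composite of the $n$ boundary maps. The cofibre of $v$ has type $n+1$, so $L_nv$ is an equivalence.

\begin{definition}
The \emph{periodic family} of $(V,v)$ consists of the elements
\[
\alpha_m=j\circ v^m\circ i\in\pi_{md-D}L_nS,\qquad m\in\Z.
\]
We use the same symbol for their images in the homotopy of $L_n\Sph$ and of $S_K$.
\end{definition}

Each $\alpha_m$ is killed by $p^a$, because $i$ is. For $m>0$ the same formula defines an element of $\pi_*S$, which lies in $F^n$ since $L_{n-1}V=0$.

The next result is the form of interpolation that we need. We state it for several families at once.

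\begin{proposition}\label{prop:interpolation}
For $1\leq k\leq r$, let $(V^{(k)},v^{(k)})$ be a periodic Moore spectrum of type $n$, with self-map of degree $d_k$ and family $\alpha^{(k)}_\bullet$. Suppose that the elements $\alpha^{(k)}_{m_k}$ all lie in the same degree $t$. Then there is an integer $P>0$, divisible by each $d_k$, such that for all integers $s,c_1,\ldots,c_r$,
\[
\sum_kc_k\,\alpha^{(k)}_{m_k+sP/d_k}=0\ \text{ in }\pi_{t+sP}S_K
\quad\Longrightarrow\quad
\sum_kc_k\,\alpha^{(k)}_{m_k}=0\ \text{ in }\pi_tS_K.
\]
\end{proposition}

\begin{proof}
The spectrum $S_K$ is the limit of a tower of spectra $L_KT$, where $T$ runs through finite spectra of type $n$ under $S$, and each $L_KT$ has finite homotopy groups \cite[\S\S4, 7, 8]{HSt}. There is thus no $\lim^1$-term. The subgroup of $\pi_tS_K$ generated by the $\alpha^{(k)}_{m_k}$ is finite, so we can choose $\eta\colon S\to T$ such that $\eta_*\colon\pi_tS_K\to\pi_tL_KT$ is injective on it.

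Consider the maps $\varphi_k=\eta\circ j\colon\Sigma^{-D_k}V^{(k)}\to T$. Any map between finite spectra of type $n$ commutes with suitable powers of given $v_n$-self-maps \cite[Theorem 11]{HS}. Passing to common powers, we find a $v_n$-self-map $u$ of $T$, of some degree $P$ divisible by each $d_k$, such that
\[
u\circ\varphi_k=\varphi_k\circ(v^{(k)})^{P/d_k}
\]
for all $k$. All of these self-maps are $K$-equivalences, so in $\pi_*L_KT$ we have
\[
\eta_*\,\alpha^{(k)}_{m_k+sP/d_k}=u^s\,\eta_*\,\alpha^{(k)}_{m_k}
\]
for every $s\in\Z$. The claim follows, as $u$ is invertible and $\eta_*$ is injective on the subgroup in question.
\end{proof}

\section{Local spheres in negative degrees}\label{sec:negative}

Let $N^0=BP_*$ and define the comodules of the chromatic resolution by the exact sequences
\begin{equation}\label{eq:chromatic}
0\to N^k\to M^k\to N^{k+1}\to0,\qquad M^k=v_k^{-1}N^k.
\end{equation}
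Thus $N^k=BP_*/(v_0^\infty,\ldots,v_{k-1}^\infty)$, which is concentrated in degrees divisible by $2p-2$.

Ravenel's localization theorem \cite{Rav84}, \cite[Chapter 7]{Rav92} realizes \eqref{eq:chromatic} as the $BP$-homology of cofibre sequences
\[
N_k\to L_kN_k\to N_{k+1},\qquad N_0=S,
\]
and identifies the cofibre $Y_j$ of $S\to L_jS$ with $\Sigma^{-j}N_{j+1}$. Since $\Sph/S$ is rational, $Y_j$ is also the cofibre of $\Sph\to L_j\Sph$. As $BP\otimes\Sph$ is connective, we obtain
\begin{equation}\label{eq:negative}
BP_t(L_j\Sph)\cong BP_t(Y_j)\cong N^{j+1}_{t+j}\qquad\text{for }t<0.
\end{equation}
For $j=0$ this group is zero.

\begin{lemma}\label{lem:annihilator}
Let $(V,v)$ be a periodic Moore spectrum of type $n$ and let $m<0$. Let $x_m\in BP_*Y_n$ be the image of $\alpha_m$ under the Hurewicz map. Then the annihilator of $x_m$ in $BP_*$ is the ideal
\[
(v_0^{a_0},\ldots,v_{n-1}^{a_{n-1}},v_n^{|m|N}).
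\]
In particular, $x_m$ has order $p^a$.
\end{lemma}

\begin{proof}
Write $Y=Y_n$, and for $h\leq n$ consider the K\"unneth spectral sequence
\[
\Tor^{BP_*}_*(BP_*Y,BP_*/J_h)\Longrightarrow BP_*(Y\otimes V_h).
\]
The $\Tor$-groups are the Koszul homology of $v_0^{a_0},\ldots,v_{h-1}^{a_{h-1}}$ acting on a shift of $N^{n+1}$. Each of these elements acts surjectively on the common kernel of the previous ones. Hence only $\Tor_h$ is non-zero, and up to a shift it is
\[
BP_*/(J_h,v_h^\infty,\ldots,v_n^\infty).
\]

By naturality, for $h<n$ the map $w_h$ acts on $BP_*(Y\otimes V_h)$ as multiplication by $v_h^{a_h}$, which is surjective. Therefore the boundary map from $BP_*(Y\otimes V_{h+1})$ to a shift of $BP_*(Y\otimes V_h)$ is injective. Composing these, we see that
\[
j_*\colon BP_*(Y\otimes V)\to BP_{*-D}(Y)
\]
is injective.

We have $BP_*L_nV\cong v_n^{-1}BP_*/J$, and $BP_*(Y\otimes V)$ is its quotient by $BP_*/J$. The Hurewicz image of $v^m\circ i$ is $v_n^{mN}$. Its class in the quotient has the stated annihilator, and $x_m$ is the image of this class under $j_*$.
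\end{proof}

We next record the weights of the groups \eqref{eq:negative}. Put $\gamma=1+p$, and let $\psi\colon BP\to BP$ be the Adams operation, a map of homotopy ring spectra which acts on $\pi_{2k}BP$ as multiplication by $\gamma^k$ \cite{Araki}. It acts naturally on $BP_*X$ for any spectrum $X$, and $\psi(bx)=\psi(b)\psi(x)$ for $b\in BP_*$.

\begin{lemma}\label{lem:weights}
Let $t<0$. If $BP_t(L_j\Sph)$ is non-zero, then $2p-2$ divides $t+j$, and $\psi$ acts on this group as multiplication by $\gamma^{(t+j)/2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:negative}, it suffices to show that $\psi$ acts on $BP_*N_k=N^k$ as $\gamma^e$ in degree $2e$. This is true for $k=0$, so assume it for $k$.

Any homogeneous $y\in M^k$ has a multiple $v_k^ry$ lying in $N^k$. Writing $|y|=2e$, we have
\[
\gamma^{r|v_k|/2}\,v_k^r\,\psi(y)=\psi(v_k^ry)=\gamma^{r|v_k|/2+e}\,v_k^r\,y.
\]
As $v_k$ acts invertibly on $M^k$, this gives $\psi(y)=\gamma^ey$. The claim for $k+1$ follows, since $M^k\to N^{k+1}$ is surjective and induced by a map of spectra.
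\end{proof}

\section{The homology of the $K(n)$-local sphere}\label{sec:homology}

In this section we assume that $p>n+1$. In particular, $p$ is odd.

\begin{warning}
The homology we use is uncompleted: $BP_*S_K$ means $\pi_*(BP\otimes S_K)$. The completed version $\pi_*L_KBP$ is torsion-free, so every $\alpha_m$ vanishes in it.
\end{warning}

For a non-empty subset $I\subseteq\{1,\ldots,n\}$, we write
\[
d(I)=\sum_{i\in I}(2i-1),\qquad \epsilon(I)=d(I)-\max I+1.
\]
We have $d(I)\leq n^2$. Since $d(I)\geq2\max I-1$, we also have
\begin{equation}\label{eq:positive}
\epsilon(I)\geq\max I>0.
\end{equation}

The spectra appearing in the next statement are the summands in Hopkins' conjecture \cite[Conjecture 4.2]{Hovey}.

\begin{theorem}[Filtered chromatic splitting, \cite{OAI1}]\label{thm:splitting}
Let $p>n+1$. The canonical map $L_{n-1}\Sph\to L_{n-1}S_K$ factors as
\[
L_{n-1}\Sph=X_1\to X_2\to\cdots\to X_{2^n}=L_{n-1}S_K,
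\]
where the successive cofibres are, in some order, the spectra
\[
\Sigma^{-d(I)}L_{n-\max I}\,\Sph,\qquad\varnothing\neq I\subseteq\{1,\ldots,n\}.
\]
\end{theorem}

\begin{definition}\label{def:c}
A non-empty subset $I\subseteq\{1,\ldots,n-1\}$ is \emph{resonant} if $2p-2$ divides $\epsilon(I)$. We put
\[
c(p,n)=\sum_{I\text{ resonant}}\big(1+\nu_p(\epsilon(I))\big),
\]
where $\nu_p$ is the $p$-adic valuation. This is finite by \eqref{eq:positive}.
\end{definition}

\begin{remark}\label{rem:czero}
For $I\subseteq\{1,\ldots,n-1\}$ we have $\epsilon(I)\leq(n-1)(n-2)+1$, and this bound is odd. Hence $c(p,n)=0$ as soon as $2p-2>(n-1)(n-2)$.
\end{remark}

\begin{theorem}\label{thm:kernel}
Let $p>n+1$ and $t<-n^2-1$. The kernel of $BP_t(L_n\Sph)\to BP_t(S_K)$ is killed by $p^{c(p,n)}$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:weights} we may assume that $2p-2$ divides $t+n$. Put $w=(t+n)/2$, so that $\psi$ acts on $BP_t(L_n\Sph)$ as $\gamma^w$.

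Let $Q$ be the cofibre of $L_n\Sph\to S_K$. The kernel we want to bound is the image of the boundary map
\[
\partial\colon BP_{t+1}(Q)\to BP_t(L_n\Sph),
\]
which commutes with $\psi$. By the chromatic fracture square, $Q$ is also the cofibre of $L_{n-1}\Sph\to L_{n-1}S_K$. It therefore has a finite filtration by the spectra $X_k/X_1$, with the layers listed in Theorem \ref{thm:splitting}. Consequently $BP_{t+1}(Q)$ has a finite $\psi$-stable filtration whose graded pieces are subquotients of the groups
\[
B_I=BP_{t+1+d(I)}(L_{n-\max I}\,\Sph),
\]
one for each $I$.

Our assumption on $t$ gives $t+1+d(I)<0$, so \eqref{eq:negative} and Lemma \ref{lem:weights} apply to $B_I$. If $\max I=n$, then $B_I=0$. Otherwise, note that
\[
(t+1+d(I))+(n-\max I)=2w+\epsilon(I).
\]
Thus $B_I=0$ unless $I$ is resonant, and in that case $\psi$ acts on $B_I$ as $\gamma^{w+\epsilon(I)/2}$. It follows that the operator
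\[
\prod_{I\text{ resonant}}\big(\psi-\gamma^{w+\epsilon(I)/2}\big)
\]
annihilates $BP_{t+1}(Q)$, and hence also the image of $\partial$.

On that image $\psi=\gamma^w$, so the operator is a unit multiple of the number $\prod_I(\gamma^{\epsilon(I)/2}-1)$. As $p$ is odd and $\gamma=1+p$, we have
\[
\nu_p(\gamma^{\epsilon(I)/2}-1)=1+\nu_p(\epsilon(I)).
\]
The product therefore has valuation $c(p,n)$.
\end{proof}

\section{Families in the stable stems}\label{sec:stems}

We continue to assume that $p>n+1$, and write $c=c(p,n)$.

\begin{theorem}\label{thm:families}
Let $(V,v)$ be a periodic Moore spectrum of type $n$. Every arithmetic progression of positive integers contains an arithmetic progression of $m$ for which $\alpha_m\in\pi_*S$ has order at least $p^{a-c}$ in $\pi_*S_K$.
\end{theorem}

\begin{proof}
Extend the given progression to a residue class in $\Z$, and choose $m_0<0$ in this class such that $t=m_0d-D<-n^2-1$. Suppose that $k\alpha_{m_0}=0$ in $\pi_tS_K$ for some integer $k$. Then the Hurewicz image of $k\alpha_{m_0}$ in $BP_t(L_n\Sph)$ maps to zero in $BP_t(S_K)$. By Theorem \ref{thm:kernel} we get $p^ck\,x_{m_0}=0$, and so $p^a$ divides $p^ck$ by Lemma \ref{lem:annihilator}. Hence $\alpha_{m_0}$ has order at least $p^{a-c}$ in $\pi_tS_K$.

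By Proposition \ref{prop:interpolation}, the same holds for every $\alpha_m$ with $m\equiv m_0$ modulo $P/d$. The members of the given progression which satisfy this congruence form the required progression.
\end{proof}

\begin{theorem}\label{thm:layers}
Let $n\geq2$ and $r\geq1$. There is an arithmetic progression of $t>0$ for which the image of $F^n\pi_tS$ in $\pi_tS_K$ contains a subgroup isomorphic to $(\Z/p^r)^r$. The same is true of $F^n\pi_tS/F^{n+1}\pi_tS$.
\end{theorem}

\begin{proof}
We first construct $r$ families which meet in a common degree. Let $W$ be a generalized Moore spectrum of type $n-1$ with $a=r+c$, and let $w$ be a self-map of $W$ inducing $v_{n-1}^b$. Put $\ell_1=1$. Given $\ell_k$, let $V^{(k)}$ be the cofibre of $w^{\ell_k}$, make it periodic by choosing a self-map of some degree $d_k$, and put
\[
\ell_{k+1}=\ell_k+d_1\cdots d_k.
\]
For $k\leq r$ we have $\ell_r\equiv\ell_k$ modulo $d_k$. The dimensions of the top cells differ by $D_r-D_k=(\ell_r-\ell_k)\,b\,|v_{n-1}|$, so also $D_r\equiv D_k$ modulo $d_k$.

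Choose $t\equiv-D_r$ modulo $d_1\cdots d_r$ with $t<-D_r-n^2-1$. Then each $m_k=(t+D_k)/d_k$ is a negative integer, and the elements $\alpha^{(k)}_{m_k}$ all lie in degree $t$. Write $x^{(k)}\in BP_tY_n$ for their Hurewicz images.

Suppose that $\sum_kc_k\alpha^{(k)}_{m_k}=0$ in $\pi_tS_K$. By Theorem \ref{thm:kernel},
\[
\sum_kp^cc_k\,x^{(k)}=0.
\]
Multiply this relation by $v_{n-1}^{b\ell_r-1}$. By Lemma \ref{lem:annihilator}, this kills $x^{(k)}$ for $k<r$, and what remains forces $p^a\mid p^cc_r$. So the last term of the relation is zero, and we can repeat the argument with $r-1$ terms. We conclude that $p^r$ divides every $c_k$.

By Proposition \ref{prop:interpolation}, the same is true of any relation between the elements $\alpha^{(k)}_{m_k+sP/d_k}$ in $\pi_{t+sP}S_K$. For large $s$ these elements come from $F^n\pi_{t+sP}S$, and the finite group they generate surjects onto $(\Z/p^r)^r$. Both claims follow, since the map to $\pi_*S_K$ kills $F^{n+1}$ and every quotient of a finite abelian group is isomorphic to a subgroup of it.
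\end{proof}

\begin{example}
At height four we have $c(p,4)=0$ for all $p\geq7$, by Remark \ref{rem:czero}. So Theorem \ref{thm:families} applies to Toda's complex $V(3)$, equipped with any self-map inducing a power of $v_4$. At height five and $p=7$, the only resonant subset is $\{2,3,4\}$, with $\epsilon=12$. Thus $c(7,5)=1$, and every periodic Moore spectrum of type five with $a\geq2$ gives an infinite family.
\end{example}

\part{Cohomology of the stabilizer group and Greek letter elements}

We now prove Theorem D. Nothing in this part uses Theorem \ref{thm:splitting}, and the prime is arbitrary unless stated otherwise.

\section{Vanishing below the $n$-line}\label{sec:vanishing}

\begin{notation}
Let $E$ be the Lubin--Tate spectrum of the Honda formal group of height $n$ over $\mathbb{F}_{p^n}$, with maximal ideal $\mfrak\subseteq E_0$, and let $I_h=(v_0,\ldots,v_{h-1})$. For a finitely generated $E_*$-module $M$ with a compatible continuous action of $\G_n$, we abbreviate
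\[
\rmH^{s,t}(M)=\rmH^s_{\mathrm{cts}}(\G_n,M_t).
\]
\end{notation}

The cohomology of $\G_n$ with finite coefficients is finite in each degree. As in \cite[Part 3]{BP}, the filtration by powers of $\mfrak$ therefore gives
\begin{equation}\label{eq:limit}
\rmH^{s,t}(M)\cong\varprojlim_k\rmH^{s,t}(M/\mfrak^kM).
\end{equation}

\begin{definition}
We say that $(p,n)$ is \emph{cohomologically finite} if $\rmH^{s,t}(E_*)$ is a finitely generated $\Z_p$-module for all $s$ and $t$.
\end{definition}

\begin{theorem}[Finite generation, \cite{OAI2}]\label{thm:fg}
For every $p$, $n$ and $t$, the $\Z_p$-module $\pi_tS_K$ is finitely generated.
\end{theorem}

\begin{proposition}\label{prop:finite}
If $p>n+1$ and $2p-1>n^2$, then $(p,n)$ is cohomologically finite.
\end{proposition}

\begin{proof}
The descent spectral sequence $\rmH^{s,t}(E_*)\Rightarrow\pi_{t-s}S_K$ of \cite{DH} is concentrated in $s\leq n^2$ and in degrees $t$ divisible by $2p-2$. The shortest possible differential is $d_{2p-1}$, so the spectral sequence collapses. Each $\rmH^{s,t}(E_*)$ is thus a subquotient of $\pi_{t-s}S_K$, and Theorem \ref{thm:fg} applies.
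\end{proof}

\begin{theorem}\label{thm:vanishing}
Suppose that $(p,n)$ is cohomologically finite. There is an integer $t_0<0$ such that
\[
\rmH^{s,t}(E_*/J_h)=0\qquad\text{for }s<n-h\text{ and }t<t_0,
\]
for every $0\leq h\leq n$ and every invariant ideal $J_h=(v_0^{a_0},\ldots,v_{h-1}^{a_{h-1}})$.
\end{theorem}

\begin{proof}
The group $\G_n$ fixes $v_k$ modulo $I_k$. Ordering the monomials in $v_0,\ldots,v_{h-1}$ lexicographically, we obtain a finite equivariant filtration of $E_*/J_h$ with quotients $\Sigma^eE_*/I_h$, where $e\geq0$. It is therefore enough to treat $J_h=I_h$. We do so by downward induction on $h$, there being nothing to prove for $h=n$.

Suppose that $\rmH^{s,t}(E_*/I_{h+1})=0$ for $s<n-h-1$ and $t<t_1$, where $t_1<0$. Fix $s<n-h$ and write $A_t=\rmH^{s,t}(E_*/I_h)$. By the long exact sequence of $v_h$, the map
\begin{equation}\label{eq:injective}
v_h\colon A_{t-|v_h|}\to A_t
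\end{equation}
is injective for $t<t_1$.

First let $h\geq1$. The groups $A_t$ are finitely generated over $\Z_p$, by the long exact sequences relating the $E_*/I_k$, and are killed by $p$. So they are finite. For fixed $t<t_1$, consider the decreasing sequence of subgroups
\[
v_h^k\,A_{t-k|v_h|}\subseteq A_t.
\]
The $k$-th of these maps to zero in $\rmH^{s,t}(E_*/(I_h+\mfrak^k))$, so their intersection is zero by \eqref{eq:limit}. As $A_t$ is finite, they vanish for large $k$. The injectivity of \eqref{eq:injective} now gives $A_{t-k|v_h|}=0$ for large $k$. Applying this to the finitely many $t$ with $t_1-|v_h|\leq t<t_1$ and to each $s<n-h$ completes the step.

Now let $h=0$. Here \eqref{eq:injective} says that $A_t$ is torsion-free for $t<t_1$. The central element $\gamma=1+p$ of $\G_n$ acts on $E_t$ as $\gamma^{\pm t/2}$ and acts trivially on cohomology. So $A_t$ is torsion for $t\neq0$, and hence zero for $t<t_1$.
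\end{proof}

\section{Greek letter elements}\label{sec:greek}

Let $J=(v_0^{a_0},\ldots,v_{n-1}^{a_{n-1}})\subseteq BP_*$ be an ideal in which each generator is invariant modulo the preceding ones, and let $|J|=\sum_ha_h|v_h|$. The connecting maps of the sequences
\begin{equation}\label{eq:ses}
0\to E_*/J_h\xrightarrow{\ v_h^{a_h}\ }E_*/J_h\to E_*/J_{h+1}\to0
\end{equation}
compose to the \emph{Greek letter map}
\[
\delta\colon\rmH^{0,t}(E_*/J)\to\rmH^{n,t-|J|}(E_*).
\]
The same construction for $BP_*BP$-comodules is compatible with this one. For $J=I_n$ it sends $v_n^m$ to the classical element $\alpha_m^{(n)}$ of \cite{MRW}.

\begin{corollary}\label{cor:injective}
If $(p,n)$ is cohomologically finite, then $\delta$ is injective for $t<t_0$.
\end{corollary}

\begin{proof}
The kernel of the connecting map of \eqref{eq:ses} on $\rmH^{n-h-1,t'}(E_*/J_{h+1})$ is the image of $\rmH^{n-h-1,t'}(E_*/J_h)$. At each step we have $t'\leq t$, so this group is zero by Theorem \ref{thm:vanishing}.
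\end{proof}

\begin{theorem}\label{thm:greek}
Suppose that $(p,n)$ is cohomologically finite and that $v_n^N$ is invariant modulo $J$. Every arithmetic progression of positive integers contains an arithmetic progression of $m$ for which
\[
\delta(v_n^{mN})\in\Ext^n_{BP_*BP}(BP_*,BP_*)
\]
is non-zero, and remains so in $\rmH^{n,*}(E_*)$.
\end{theorem}

\begin{proof}
Choose $m_0$ in the residue class of the progression with $m_0N|v_n|<t_0$. By Corollary \ref{cor:injective} and \eqref{eq:limit}, the class $\delta(v_n^{m_0N})$ is non-zero in the cohomology of $E_*/\mfrak^k$ for some $k$.

We now compute this reduction using only finite-length modules. Choose integers $b_0,\ldots,b_{n-1}\geq k$ in turn, with $b_h$ divisible by so large a power of $p$ that $v_h^{b_h}$ is invariant modulo $(v_0^{a_0+b_0},\ldots,v_{h-1}^{a_{h-1}+b_{h-1}})$. Put
\[
J^{(h)}=(v_0^{a_0},\ldots,v_{h-1}^{a_{h-1}},v_h^{b_h},\ldots,v_{n-1}^{b_{n-1}}),
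\]
and let $\widetilde J^{(h)}$ be the same ideal with $b_h$ replaced by $a_h+b_h$. These ideals are invariant, and \eqref{eq:ses} maps onto the exact sequence
\[
0\to E_*/J^{(h)}\xrightarrow{\ v_h^{a_h}\ }E_*/\widetilde J^{(h)}\to E_*/J^{(h+1)}\to0.
\]
The connecting maps of these $n$ sequences compose to the reduction of $\delta$ modulo $J^{(0)}\subseteq\mfrak^kE_*$.

For a large power $P$ of $p$, the unit $v_n^{PN}$ is invariant modulo all of these ideals, so multiplication by it is an automorphism of each sequence. Hence
\[
\delta(v_n^{(m_0+sP)N})\equiv v_n^{sPN}\,\delta(v_n^{m_0N})\not\equiv0\pmod{J^{(0)}}
\]
for all $s\in\Z$. For positive exponents, these classes are the images of the corresponding elements of $\Ext_{BP_*BP}$.
\end{proof}

\begin{theorem}\label{thm:allprimes}
If $(p,n)$ is cohomologically finite, then the conclusions of Theorems \ref{thm:families} and \ref{thm:layers} hold with $c=0$, with no further condition on $p$.
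\end{theorem}

\begin{proof}
Let $(V,v)$ be a periodic Moore spectrum. The geometric boundary theorem \cite[Theorem 2.3.4]{Rav86}, applied in the $E$-based Adams spectral sequence, shows that $\alpha_m$ has filtration at least $n$ and is represented there by $\pm\delta(v_n^{mN})$. The same is then true in the descent spectral sequence for $S_K$.

A differential hitting bidegree $(n,t)$ starts in a bidegree $(s,t')$ with $s<n$ and $t'<t$. By Theorem \ref{thm:vanishing}, there are no such differentials when $t<t_0$. Together with Corollary \ref{cor:injective}, this shows that $\alpha_m$ has order $p^a$ in $\pi_*S_K$ for $m\ll0$. Proposition \ref{prop:interpolation} now gives the conclusion of Theorem \ref{thm:families} as before.

For Theorem \ref{thm:layers}, use the spectra $V^{(k)}$ from its proof with $a=r$, and take $t\ll0$. Let $J$ be the ideal of $V^{(r)}$, and suppose that the self-map of $V^{(k)}$ induces $v_n^{N_k}$. By naturality of the connecting maps, $\alpha^{(k)}_{m_k}$ is represented up to sign by the image under $\delta$ of
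\[
v_{n-1}^{b(\ell_r-\ell_k)}\,v_n^{m_kN_k}\in\rmH^{0,*}(E_*/J).
\]
These $r$ monomials have distinct exponents of $v_{n-1}$, all less than $b\ell_r$, so they generate a copy of $(\Z/p^r)^r$. This group injects into the $E_\infty$-page by the previous paragraph. Thus in any relation between the $\alpha^{(k)}_{m_k}$ in $\pi_tS_K$, all coefficients are divisible by $p^r$. The rest of the proof is unchanged.
\end{proof}

\end{document}
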